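\documentclass{amsart}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand*\R{\mathbb{R}}
\newcommand*\D{\mathrm{d}}
\newcommand*\mr{\mathring}
\newcommand*\eqdef{\overset{\mbox{\tiny{def}}}{=}}
\newcommand*\sA{\mathsf{A}}
\newcommand*\sB{\mathsf{B}}
\newcommand*\sC{\mathsf{C}}
\newcommand*\sh{\mathsf{h}}
\newcommand*\cO{\mathcal{O}}
\newcommand*\cM{\mathcal{M}}
\newcommand*\cN{\mathcal{N}}
\newcommand*\cK{\mathcal{K}}
\newcommand*\cD{\mathcal{D}}
\newcommand*\Rem{\mathscr{R}}
\numberwithin{equation}{section}

\begin{document}
\title[Wave trains for the membrane equation]{Global stability and instability of wave trains for the membrane equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

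\begin{abstract}
We prove that a planar travelling wave of the relativistic membrane equation is globally asymptotically stable under small compactly supported perturbations, provided only that its slope is bounded together with its derivatives. This holds in every dimension $d\geq 2$ and every codimension. The amplitude is arbitrary and, unlike in earlier work, the profile need not decay. We also prove a converse: every other spatially periodic plane-symmetric solution is exponentially and nonlinearly unstable. Thus a periodic plane-symmetric membrane is stable exactly when it is a simple wave. The stability proof rests on global Sobolev inequalities adapted to null hyperplanes, which remove the need for a growing energy hierarchy, and on an exact cancellation in the oscillating nonlinearity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The weighted Gagliardo-Nirenberg-Sobolev inequalities of Abbrescia and Wong \cite{AW21} grew out of the following question: which large plane-symmetric solutions of the membrane equation survive a perturbation that breaks the symmetry? For $\phi:\R^{1+d}\to\R^m$ the equation is
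\begin{equation}\label{eq:membrane}
g^{\alpha\beta}\partial_\alpha\partial_\beta\phi=0,\qquad g_{\alpha\beta}=\eta_{\alpha\beta}+\partial_\alpha\phi\cdot\partial_\beta\phi,
\end{equation}
where $\eta$ is the Minkowski metric and $g$ is required to be Lorentzian. It says that the graph of $\phi$ is a timelike minimal submanifold. Every travelling wave $f(t-x^1)$ is a solution.

The flat solution is stable by \cite{Bre02,Lin04,AAI06}. For $m=1$, Abbrescia and Wong \cite{AW20} proved stability when $f$ has compact support and $d\geq3$, and in \cite{AW21} they analysed a semilinear model for $d=2$. Liu and Zhou \cite{LZ19} obtained global existence for $d=2$ when $f'$ decays like $|t-x^1|^{-1}$. Anderson and Zbarsky \cite{AZ20} treated compactly supported profiles for semilinear systems. In all of these results the wave is a \emph{pulse}, and most of the perturbation leaves it after a short time. Our subject is the case of a \emph{wave train}, such as $\sin(t-x^1)$, which the perturbation never leaves.

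\begin{thm}[Stability of travelling waves]\label{thm:stab}
Let $d\geq2$ and $m\geq1$. Let $f:\R\to\R^m$ be smooth, with $f'$ and each of its derivatives bounded. For all $k\in\mathbb N$ and $R>0$ there are $N_0,\epsilon_0,C_0>0$ with the following property. If $\psi_0,\psi_1\in C_0^\infty(B(0,R))$ and $\epsilon\eqdef\|(\psi_0,\psi_1)\|_{C^{N_0}}\leq\epsilon_0$, then the solution of \eqref{eq:membrane} with data
\[ \phi(0,x)=f(-x^1)+\psi_0(x),\qquad \partial_t\phi(0,x)=f'(-x^1)+\psi_1(x) \]
is global and smooth, and
\begin{equation}\label{eq:maindecay}
\sum_{|K|\leq k}\ \sup_{x}\bigl|\partial_{t,x}^K\bigl(\phi(t,x)-f(t-x^1)\bigr)\bigr|\leq C_0\,\epsilon\,(1+|t|)^{-1/20}.
\end{equation}
\end{thm}

For periodic backgrounds we can answer the opening question completely. Call a solution $\mr\phi(t,x^1)$ \emph{simple} if some constant non-zero null vector is everywhere tangent to its graph in $\R^{1,1+m}$. A periodic simple solution is, up to a spatial rotation, a travelling wave. Call $\mr\phi$ \emph{stable} if for all $k,R$ and $\delta>0$ there are $N$ and $\epsilon>0$ such that the following holds. Every smooth perturbation of the data, supported in $B(0,R)$ and of $C^N$ norm at most $\epsilon$, gives a solution $\mr\phi+\psi$ with $\|(\psi,\partial_t\psi)(t)\|_{C^k}\leq\delta$ for all $t\geq0$.

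\begin{thm}[Classification of periodic backgrounds]\label{thm:class}
Let $d\geq2$ and $m\geq1$. Let $\mr\phi(t,x^1)$ be a smooth global solution of \eqref{eq:membrane} that is periodic in $x^1$. Then $\mr\phi$ is stable if and only if it is simple. If it is not simple, the following hold.
\begin{enumerate}
\item For every small $\zeta>0$ the linearized equation has a solution
\[ e^{\lambda t}\cos(\zeta x^2)\,\psi_\zeta(t,x^1),\]
with $\psi_\zeta\not\equiv0$ smooth and doubly periodic. The ratio $\lambda/\zeta$ has a positive limit as $\zeta\to0$.
\item There are $k$, $R$ and $\delta_*>0$ such that, for every $N$, there exist perturbations in $C_0^\infty(B(0,R))$ of arbitrarily small $C^N$ norm $\epsilon$ for which $\|(\psi,\partial_t\psi)(t)\|_{C^k}\geq\delta_*$ at some time $t\lesssim\ln(1/\epsilon)$.
\end{enumerate}
\end{thm}

\begin{rmk}[Standing waves]
Let $\ell(\theta)$ parametrize a non-constant periodic graph by arclength. Releasing it from rest gives the global solution $(t,\frac12\ell(\theta+t)+\frac12\ell(\theta-t))$. This is not simple, so it is unstable whatever its amplitude. For pulses there is no such dichotomy, because two opposite pulses separate in finite time; see \cite{AW20}.
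\end{rmk}

\begin{rmk}[Sharpness]
We make no attempt to optimize the exponent in \eqref{eq:maindecay}. Along outgoing light rays transversal to the wave fronts we obtain the free rate $t^{-(d-1)/2}$; see Remark \ref{rmk:radiation}. The integer $k$ in Theorem \ref{thm:class} is not explicit.
\end{rmk}

Two difficulties separate trains from pulses. The first concerns commutation. Lorentz boosts falling on a pulse produce growing coefficients, which is the origin of the energy hierarchy in \cite{AW20,AW21}. On a train each boost costs a factor of $t$ throughout the light cone. The second concerns the nonlinearity. With $u\sim t-x^1$ and $\partial_v\sim\partial_t+\partial_{x^1}$, the perturbation satisfies
\begin{equation}\label{eq:model}
\Box\psi=f''(u)\,|\partial_v\psi|^2+\cdots.
\end{equation}
This term is not a null form, so it lies outside even the variable coefficient theory of \cite{AZ22}. Such terms can cause small data blow-up when $d\leq3$ \cite{John81}, and for a train the coefficient has no decay at all.

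For the first difficulty, the only weighted vector fields that we let act on $f$ are tangent to the wave fronts. These fields were also used by Liu and Zhou \cite{LZ19}. Section \ref{sec:sob} gives global Sobolev inequalities for them, and one small growth rate then suffices for the energies of all orders. As in \cite{AW21}, an interpolation inequality is needed in the borderline dimension $d=2$.

For the second difficulty, we use that $f''$ is the derivative of a bounded function. When $d=2$, one integration by parts in $u$ leaves a cubic term of the non-integrable size $1/u$. The key fact is that this term is again a total derivative, for every profile and in every codimension; see \eqref{eq:normalform}.

Several standard ideas enter the proof: normal forms \cite{Sha85}, modified energies \cite{HITW15}, Alinhac's ghost weight \cite{Ali01}, and the recovery of sharp decay from growing energies by integration along characteristics, as in \cite{LR10}.

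The instability has a geometric source. Long transverse modulations see the average of the normal projection. Because the ambient metric is Lorentzian, this average has a negative eigenvalue unless the wave is simple. The effect resembles the transverse instability of counter-propagating light beams \cite{FP88}. Our passage to nonlinear instability is a variant of the arguments in \cite{GS95,FSV97}.

\section{The global Sobolev inequalities}\label{sec:sob}

Throughout Sections \ref{sec:sob}--\ref{sec:stab} we fix
\[ n=d-1,\qquad \nu=\tfrac n2\geq\tfrac12,\qquad \kappa=\tfrac1{100},\qquad\sigma=\tfrac\kappa4 .\]

\subsection{Coordinates and vector fields}
Give $\R^{1+d}$ coordinates $(u,v,y)\in\R\times\R\times\R^n$ and the flat metric $\mr g=-2\,\D u\,\D v+|\D y|^2$. On $\{u>0\}$ we use the Rosen coordinates $(u,w,Y)$:
\begin{equation}
w\eqdef v-\frac{|y|^2}{2u},\qquad Y\eqdef\frac yu,\qquad \mr g=-2\,\D u\,\D w+u^2|\D Y|^2.
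\end{equation}
From now on $\partial_u,\partial_w,\partial_Y$, and the corresponding subscripts, refer to these coordinates. Note that $\partial_w=\partial_v$. The level sets of $w$ are light cones, and $\partial_u$ is tangent to their generators. Greek indices refer to the null frame
\[ e_u=\partial_u,\qquad e_w=\partial_w,\qquad e_i=u^{-1}\partial_{Y^i}\quad(1\leq i\leq n),\]
and $eF=(e_1F,\dots,e_nF)$. Define
\begin{gather*}
\cK\eqdef\{2(u-1)(v-1)\geq|y|^2,\ u\geq1,\ v\geq1\},\\
\cD_T\eqdef\{(u,w): u,w>0,\ u+w^{1-\kappa}\leq T\}.
\end{gather*}
On $\cK$ we have $u\geq1$ and $w\geq1+|Y|^2/2$. In this section and the next, the functions to be estimated are smooth on $\cD_T\times\R^n$ and vanish outside $\cK$. Estimates are asserted for $u,w\geq1$, with constants independent of $T$.

We commute with $\partial_u$, $\partial_Y$ and
\[ S\eqdef 2w\partial_w+Y\cdot\partial_Y,\qquad [\partial_w,S]=2\partial_w,\qquad[\partial_Y,S]=\partial_Y.\]
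We also need the Cartesian derivatives in $(u,v,y)$. To avoid commuting them through the frame, we let functions depend on a parameter $z\in\R^{1+d}$, and we always evaluate at $z=0$ after differentiating. In the application the unknown $\psi$ will stand for the family of its Cartesian translates $\psi(\,\cdot+z)$. Then $\partial_z$ commutes with all the other operators, and $\partial_z^K\psi$ is a Cartesian derivative of $\psi$. Only finite jets in $z$ are used. Write
\[ Z^I=\partial_u^{\,j}S^{l}\partial_Y^J\partial_z^K,\qquad I=(j,l,J,K).\]

Let $\|\cdot\|$ be the norm of $L^2(\R^n,\D Y)$, and let $\|\cdot\|_{\mathrm{ul}}$ be the supremum of the $L^2$ norms over unit cubes. We define two functions of $(u,w)$:
\[ |F|_k\eqdef\sum_{|I|\leq k}\|Z^IF\|,\qquad \langle F\rangle_k\eqdef\sum_{|I|\leq k}\|Z^IF\|_{\mathrm{ul}}.\]
A \emph{combination} will mean a finite linear combination whose coefficients are polynomials in $1/u$. For instance $[e_\alpha,Z^I]F$ is a combination of the $Z^Je_\alpha F$ with $|J|<|I|$. Hence the position of $e_\alpha$ inside these norms is immaterial, and $|u^sF|_k\approx u^s|F|_k$.

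\subsection{The inequalities}

\begin{prop}\label{prop:sob}
The following estimates hold:
\begin{gather}
|F|_k^2(u,w)\lesssim\frac1w\int_{u-1}^u\int_{w/2}^w|F|_{k+2}^2\ \D w'\,\D u',\label{eq:sob}\\
\langle F\rangle_k^2\lesssim u\,|F|_k\,|eF|_k,\qquad |F|_k\lesssim uw^{1/2}|eF|_k,\label{eq:gns}\\
|F|_k\lesssim\int_0^w|F_w|_k\ \D w',\qquad \int_0^w\frac{|F|_k^2}{w'^2}\ \D w'\lesssim\int_0^w|F_w|_k^2\ \D w',\label{eq:hardy}\\
|Z^IF_w|\lesssim w^{-1/2}\sum_{|J|\leq|I|+1}|Z^JF|,\qquad |F_w|_k\lesssim uw^{-1/2}|eF|_{k+1}.\label{eq:gain}
\end{gather}
\end{prop}

\begin{proof}
Integration by parts in $Y$ gives $2w\partial_w\|F\|^2=2\int F\cdot SF\,\D Y+n\|F\|^2$. So $\|F\|^2$ is controlled by the average of $\|F\|^2+\|SF\|^2$ over $[w/2,w]$. The Sobolev inequality on $[u-1,u]$ then gives \eqref{eq:sob}.

The fundamental theorem of calculus in $Y^1$ gives
\begin{equation}\label{eq:agmon}
\|F\|_{\mathrm{ul}}^2\leq2\|F\|\,\|\partial_YF\|.
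\end{equation}
Since $|Y|^2\leq2w$ on the support, we also have $\|F\|\lesssim w^{1/2}\|\partial_YF\|$. These two bounds give \eqref{eq:gns}. The estimates \eqref{eq:hardy} are the fundamental theorem of calculus and Hardy's inequality in $w$. Finally, \eqref{eq:gain} follows from $2w\partial_w=S-Y\cdot\partial_Y$, the bound $|Y|^2\leq2w$, and the second part of \eqref{eq:gns}.
\end{proof}

Thus trading $e_\alpha$ for a commutation field gains the factor $r_\alpha$, where
\begin{equation}
r_u\eqdef1,\qquad r_w\eqdef w^{-1/2},\qquad r_i\eqdef u^{-1}.
\end{equation}

\begin{lem}[Products]\label{lem:prod}
The norm $\|F_1\cdots F_s\|$ is bounded by a constant times a product of norms of the factors, chosen as follows. Any one factor is measured in $\|\cdot\|$ and the others in $\|\cdot\|_{\mathrm{ul}}$. Independently, any one factor is measured without further derivatives, and the others with up to $n$ derivatives $\partial_Y$.
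\end{lem}
\begin{proof}
Use $H^n\subset L^\infty$ on each unit cube, and sum the squares over the cubes.
\end{proof}

\section{Linear estimates}\label{sec:lin}

\subsection{The commuted equation}
Let $\nabla$ be the connection of $\mr g$, and let $\Psi=u^\nu\psi$. Denote by $D_{\alpha\beta}$ the second coordinate derivative in $(u,w,Y)$, multiplied on the left by $u^{-1}$ for each $Y$ index. A direct computation gives
\begin{equation}\label{eq:hess}
\begin{gathered}
u^\nu\nabla^2_{uu}\psi=D_{uu}\Psi-2\nu u^{-1}\Psi_u+\nu(\nu+1)u^{-2}\Psi,\\
u^\nu\nabla^2_{ui}\psi=D_{ui}\Psi-(1+\nu)u^{-1}e_i\Psi,\qquad u^\nu\nabla^2_{wi}\psi=D_{wi}\Psi,\\
u^\nu\nabla^2_{ij}\psi=D_{ij}\Psi-u^{-1}\delta_{ij}\Psi_w,\qquad u^\nu\nabla^2_{ww}\psi=D_{ww}\Psi,\\
u^\nu\Box_{\mr g}\psi=P_0\Psi,\qquad P_0\eqdef-2\partial_u\partial_w+u^{-2}\Delta_Y.
\end{gathered}
\end{equation}
The operator $u^2P_0$ commutes with $u^2\partial_u$, $\partial_Y$ and $\partial_z$, and $P_0S=(S+2)P_0$. For $I=(j,l,J,K)$ we therefore set
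\[ \Gamma^I\eqdef(u^2\partial_u)^jS^l\partial_Y^J\partial_z^K.\]
Expanding $(u^2\partial_u)^j$ gives the following.

\begin{lem}\label{lem:comm}
Let $\mathcal A$ be one of $e_\alpha$, $P_0$, $D_{\alpha\beta}$. Then $u^{-2j}\mathcal A\,\Gamma^I\Psi-Z^I\mathcal A\Psi$ is a combination of the $Z^{I'}\mathcal A\Psi$ with $|I'|<|I|$ and, only when $\mathcal A=D_{u\beta}$, of the $Z^{I'}e_\beta\Psi$ with $|I'|\leq|I|$. Moreover,
\begin{equation}\label{eq:second}
|Z^ID_{\alpha\beta}\Psi|\lesssim r_\alpha\sum_{|I'|\leq|I|+1}|Z^{I'}e_\beta\Psi|.
\end{equation}
\end{lem}

\subsection{The basic energy estimate}
Let $\mu(u)$ be continuous with $u^{-1}\lesssim\mu\lesssim1$, and put $\rho(u)=\exp(-\int_1^u\mu)$. Our weights are
\begin{equation}\label{eq:weights}
\begin{gathered}
\omega_w\eqdef\mu^{1/2},\qquad \omega_u\eqdef w^{-(1+\kappa)/2},\qquad \omega_i\eqdef\mu^{1/2}w^{-\kappa/2}+w^{-(1+\sigma)/2},\\
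\Lambda\eqdef\mu^{-1/2}+w^{(1-\kappa)/2}.
\end{gathered}
\end{equation}
Note that $\omega_u\leq\omega_i$. Consider $P=P_0+h^{\alpha\beta}D_{\alpha\beta}$, where $h$ is symmetric and $h^{uw}=0$. Write $\sh^{\alpha\beta}=\sup_Y\sum_{|I|\leq1}|Z^Ih^{\alpha\beta}|$.

The next estimate allows a first order term whose coefficient $\cM$ is not integrable in $u$, as long as $\cM$ has a small approximate primitive.

\begin{prop}\label{prop:energy}
Let $\Phi$ be vector valued, let $U$ be a diagonal matrix of non-negative powers of $u$, and set $E_\alpha=U^{-1}e_\alpha\Phi$. Suppose that
\[ U^{-1}P\Phi=\cM E_w+F.\]
Assume that for all indices, without summation, and for some matrix function $\cN$,
\begin{gather}
\Lambda r_\alpha\sh^{\alpha\beta}\lesssim\delta\omega_\beta,\qquad w^{-\kappa}\sh^{\alpha\beta}\lesssim\delta\omega_\alpha\omega_\beta,\label{eq:H1}\\
w^\kappa(\sh^{uu}+\sh^{ui})+\sh^{\alpha\beta}\lesssim\delta,\label{eq:H2}\\
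|\cM|+\sum_{|I|\leq1}|Z^I\cN|\lesssim\delta\mu^{1/2}w^{\sigma-1/2},\qquad|\partial_u\cN-\cM|\lesssim\delta\mu.\label{eq:H3}
\end{gather}
If $\delta$ is small enough, the level sets of $u+w^{1-\kappa}$ are spacelike for $P$, and
\begin{equation}\label{eq:energy}
\iint_{\cD_T}\rho\sum_\alpha\omega_\alpha^2\|E_\alpha\|^2\ \D u\,\D w\lesssim\iint_{\cD_T}\rho\,\Lambda^2\|F\|^2\ \D u\,\D w.
\end{equation}
\end{prop}

\begin{proof}
Put $\mathfrak e^2=\sum\omega_\alpha^2|E_\alpha|^2$, $\chi=1+w^{-\sigma}$ and $H=\mathrm{Id}+\frac12(\cN+\cN^{\mathsf T})$. We use a multiplier $X$ whose components are the symmetric matrices
\[ X^w=\rho\chi\,U^{-1}HU^{-1},\qquad X^u=\rho\,w^{-\kappa}U^{-2},\qquad X^i=0.\]
Write $P=G^{ab}\partial_a\partial_b$ in the coordinates $(u,w,Y)$, and let
\[ J^a=G^{ab}\,\partial_b\Phi\cdot X^c\partial_c\Phi-\tfrac12G^{bc}\,\partial_b\Phi\cdot X^a\partial_c\Phi.\]
By the symmetry of $X^a$, we have $\partial_aJ^a=P\Phi\cdot X^c\partial_c\Phi+\mathcal B$, where
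\[ \mathcal B=\partial_b\Phi\cdot\partial_a(G^{ab}X^c)\partial_c\Phi-\tfrac12\,\partial_b\Phi\cdot\partial_a(G^{bc}X^a)\partial_c\Phi.\]

\textbf{The boundary term.} The part of $J$ coming from $P_0$ satisfies
\[ -J^u=\Phi_w\cdot X^w\Phi_w+\tfrac12e_i\Phi\cdot X^ue_i\Phi,\qquad -J^w=\Phi_u\cdot X^u\Phi_u+\tfrac12e_i\Phi\cdot X^we_i\Phi.\]
Its contribution to $-(J^u+(1-\kappa)w^{-\kappa}J^w)$ is therefore comparable to
\[ \rho\bigl(|E_w|^2+w^{-2\kappa}|E_u|^2+w^{-\kappa}\textstyle\sum_i|E_i|^2\bigr).\]
By \eqref{eq:H2}, the components of $h$ in the frame $(w^{-\kappa/2}e_u,w^{\kappa/2}e_w,e_i)$ are $O(\delta)$. So the contribution of $h$ is $O(\delta)$ times the same quantity, and the level sets are spacelike. The divergence theorem gives $\int_{\cD_T\times\R^n}\partial_aJ^a\leq0$.

\textbf{The flat bulk term.} The part of $\mathcal B$ coming from $P_0$ is
\begin{multline*}
-\Phi_w\cdot(\partial_uX^w)\Phi_w-\Phi_u\cdot(\partial_wX^u)\Phi_u\\
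-\tfrac12e_i\Phi\cdot(\partial_wX^w+\partial_uX^u-2u^{-1}X^u)e_i\Phi+e_i\Phi\cdot(e_iX^w)\Phi_w.
\end{multline*}
Derivatives of $\rho$, $\chi$ and $w^{-\kappa}$ contribute at least $c_0\rho\,\mathfrak e^2$, for some $c_0>0$. The term with $u^{-1}X^u$ is non-negative. Derivatives of $U^{-1}$ give non-negative terms, up to $O(\delta\rho u^{-1}|E_w|^2)$. By \eqref{eq:H3} and \eqref{eq:gain}, we have $|\partial_wH|\lesssim\delta\omega_i^2$ and $|e_iH|\lesssim\delta\omega_w\omega_i$. So the flat bulk term is at least
\[ (c_0-O(\delta))\rho\,\mathfrak e^2-\rho\chi\,E_w\cdot(\partial_u\cN)E_w.\]

\textbf{The error terms.} Observe that $|E_w|+w^{-\kappa}|E_u|\lesssim\Lambda\mathfrak e$ and $r_w\leq w^{-\kappa}$. The part of $\mathcal B$ coming from $h$ is thus bounded by a multiple of
\[ \rho\sum_{\alpha,\beta}\Bigl(r_\alpha\sh^{\alpha\beta}|E_\beta|\,\Lambda\mathfrak e+w^{-\kappa}\sh^{\alpha\beta}|E_\alpha||E_\beta|\Bigr)\lesssim\delta\rho\,\mathfrak e^2,\]
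where we used \eqref{eq:H1}. By \eqref{eq:H3} we have $|\cM||\cN|\lesssim\delta\mu$ and $w^{-\kappa}|\cM|\lesssim\delta\omega_w\omega_u$. Hence
\[ P\Phi\cdot X^c\partial_c\Phi=\rho\chi\,E_w\cdot\cM E_w+O(\delta\rho\,\mathfrak e^2+\rho\Lambda|F|\mathfrak e).\]
The terms with $\cM$ and $\partial_u\cN$ cancel up to $O(\delta\rho\,\mathfrak e^2)$. Integrating and using Cauchy-Schwarz gives \eqref{eq:energy}.
\end{proof}

\subsection{An estimate for the undifferentiated solution}

\begin{lem}\label{lem:riemann}
If $P_0\Psi=\partial_uF_1+F_2$ and $1\leq u_*\leq u$, then
\begin{multline*}
\|\Psi(u,w)\|\lesssim\int_1^w\biggl(\int_1^u\|F_2\|\,\D u'+\int_1^{u_*}\|\partial_uF_1\|\,\D u'\\
+\sup_{u'\leq u}\|F_1\|+w\int_{u_*}^u\frac{\|\Delta_YF_1\|}{u'^2}\,\D u'\biggr)\D w'.
\end{multline*}
\end{lem}
\begin{proof}
Take the Fourier transform in $Y$, with dual variable $\xi$. In the variables $(-1/u,w)$ we obtain a Klein-Gordon equation with zero characteristic data. Riemann's formula gives
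\[ \hat\Psi(u,w)=-\frac12\int_1^w\!\!\int_1^uJ_0\Bigl(|\xi|\sqrt{2(\tfrac1{u'}-\tfrac1u)(w-w')}\Bigr)(\partial_u\hat F_1+\hat F_2)\ \D u'\,\D w'.\]
The Bessel function satisfies $|J_0(s)|\leq1$ and $|J_0'(s)|\leq s/2$. So the kernel is bounded by $1$, and its $u'$ derivative by $|\xi|^2w/(2u'^2)$. Integrate the $F_1$ term by parts on $[u_*,u]$ and apply Plancherel's theorem.
\end{proof}

\section{Stability of travelling waves}\label{sec:stab}

We now prove Theorem \ref{thm:stab}. By the reflection $(t,x^1)\mapsto(-t,-x^1)$ it suffices to treat $t\geq0$. Fix $N\geq k+2d+30$, put $M=N-10$, and take $N_0$ large compared with $N$.

\subsection{The perturbation equation}
Let $u=(t-x^1)/\sqrt2+\text{const}$, and relabel the profile so that the wave is $f(u)$. Set
\[ a\eqdef f',\qquad b\eqdef f'',\qquad v\eqdef\frac{t+x^1}{\sqrt2}-\frac12\int_0^u|a|^2+\text{const},\qquad y\eqdef(x^2,\dots,x^d).\]
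As in \cite{AW20}, the metric induced on the wave is $\eta+|a|^2\D u^2=\mr g$. The $\eta$-Hessians of $f$ and $v$ are $b\,\D u^2$ and $-(a\cdot b)\,\D u^2$. So for $\phi=f+\psi$, equation \eqref{eq:membrane} becomes
\begin{equation}\label{eq:pert}
g^{\alpha\beta}\nabla^2_{\alpha\beta}\psi=-g^{uu}\bigl(b-(a\cdot b)\psi_w\bigr).
\end{equation}
The translate $\psi(\,\cdot+z)$ solves the same equation with a translated profile. Thus all $Z$ derivatives of $a$ and $b$ are bounded.

By local theory the solution exists for $0\leq t\leq1$, where it is compactly supported and of size $O(\epsilon)$ in $C^{N+2}$. Multiply it by a function of $t$ that vanishes near $t\leq0$ and equals $1$ for $t\geq\frac12$. The product solves \eqref{eq:pert} with an extra source term, supported in a fixed compact set. Choose the constants in $u$ and $v$ so that this set lies in $\cK$. We now solve this forced equation with zero data in the past, and again call the solution $\psi$. By uniqueness it continues the original solution for $t\geq\frac12$. By finite speed of propagation it vanishes outside $\cK$. Below, $\mathfrak f$ denotes a source term supported in the fixed compact set, with $|\mathfrak f|_N\lesssim\epsilon$.

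Put $\Psi=u^\nu\psi$ and
\[ A\eqdef\psi_w,\qquad B\eqdef(u^{-\nu}\Psi_u,\ u^{-1}\psi),\qquad C\eqdef e\psi.\]
Then $\psi_u$ is a linear function of $B$. We write $\cO(AC)$ for a sum of terms, each the product of a component of $A$, a component of $C$, and a smooth function of $(u^{-1},a,b,A,B,C)$ defined for small $A,B,C$. The same notation is used for other monomials.

Since $\eta^{-1}=\mr g^{-1}+|a|^2e_w\otimes e_w$, inverting $g=\eta+\D\phi\cdot\D\phi$ gives
\[ g^{\alpha\beta}=\mr g^{\alpha\beta}+|a|^2\delta^\alpha_w\delta^\beta_w-\Xi^\alpha\cdot\Theta^{-1}\Xi^\beta,\]
where
\begin{gather*}
\Xi^u=-A,\qquad\Xi^w=-(a+\psi_u-|a|^2A),\qquad\Xi^i=C_i,\\
\Theta=\mathrm{Id}-(a+\psi_u)\otimes A-A\otimes(a+\psi_u)+|a|^2A\otimes A+C_i\otimes C_i.
\end{gather*}
We divide \eqref{eq:pert} by $-g^{uw}=1+\cO(A)$, and set $h=g^{-1}/(-g^{uw})-\mr g^{-1}$. Then
\begin{equation}\label{eq:h}
\begin{gathered}
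h^{uw}=0,\qquad h^{uu}=\cO(AA),\qquad h^{ui}=\cO(AC),\qquad h^{wi}=\cO(C),\\
h^{ij}=\cO(A)+\cO(CC),\qquad h^{ww}=\cO(B)+\cO(C).
\end{gathered}
\end{equation}
For the last entry, note that $\psi_u=0$ and $C=0$ imply $g(e_u,e_u)=g(e_u,e_i)=0$, and hence $g^{ww}=0$. We need two of the components more precisely:
\begin{equation}\label{eq:hprecise}
\begin{aligned}
h^{ww}&=-2a\cdot\psi_u+\cO(AB)+\cO(BB)+\cO(C),\\
-h^{uu}&=|A|^2(1+a\cdot A)+\cO(AAAA)+\cO(AAAB)+\cO(AACC).
\end{aligned}
\end{equation}
With $P=P_0+h^{\alpha\beta}D_{\alpha\beta}$, the identities \eqref{eq:hess} give
\begin{equation}\label{eq:main}
u^{-\nu}P\Psi=-h^{uu}\bigl(b-(a\cdot b)A\bigr)+u^{-1}\bigl(h^{uu}\cO(B)+h^{ui}\cO(C)+h^{ii}A\bigr)+\mathfrak f.
\end{equation}
The first term on the right equals $b|A|^2+\cO(AAA)+\cO(ACC)$.

\subsection{The bootstrap assumption and pointwise estimates}
Let $c\in(0,\frac14]$ be a small absolute constant, fixed in the proof of Proposition \ref{prop:point}, and let $\gamma=c\sigma$. Define
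\begin{multline*}
\mathfrak E(T)^2\eqdef\sup_{u_0\geq1}\ u_0^{-2\gamma}\iint_{\cD_T\cap\{u_0-1\leq u\leq u_0\}}|\Psi_w|_N^2+w^{-\kappa}|e\Psi|_N^2\ \D u\,\D w\\
+\iint_{\cD_T}u^{-2\gamma}\bigl(w^{-1-\kappa}|\Psi_u|_N^2+w^{-1-\sigma}|e\Psi|_N^2\bigr)\ \D u\,\D w.
\end{multline*}
Our bootstrap assumption is that the solution exists on $\cD_T\times\R^n$, with
\begin{equation}\label{eq:BA}
\mathfrak E(T)\leq\delta,\qquad \epsilon\leq\delta\ll1.
\end{equation}
Implicit constants are independent of $T$, $\epsilon$ and $\delta$.

Let $\mu_1(u)$ be $\delta^{-2}$ times the second integral in $\mathfrak E(T)^2$, restricted to the slab $u-1\leq u'\leq u$. Then $\mu_1$ is continuous, $0\leq\mu_1\leq1$ and $\int\mu_1\leq1$. Let $\mu_2$ be any continuous function with $0\leq\mu_2\leq1$ and $\int\mu_2\leq3$. We take
\begin{equation}\label{eq:mu}
\mu=\frac{2\gamma}u+\mu_1+\mu_2,\qquad\text{so that}\qquad\rho\approx u^{-2\gamma}.
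\end{equation}
From \eqref{eq:sob} and \eqref{eq:hardy} we obtain
\begin{equation}\label{eq:crude}
\begin{gathered}
|\Psi_w|_{N-2}\lesssim\delta u^\gamma w^{-1/2},\qquad|\Psi|_{N-2}\lesssim\delta u^\gamma w^{1/2},\\
|\Psi_u|_{N-2}\lesssim\delta u^\gamma\mu^{1/2}w^{\kappa/2},\qquad|e\Psi|_{N-2}\lesssim\delta u^\gamma\min\bigl(w^{(\kappa-1)/2},\mu^{1/2}w^{\sigma/2}\bigr).
\end{gathered}
\end{equation}
Then \eqref{eq:gns} and \eqref{eq:gain} give
\begin{equation}\label{eq:crude2}
\langle\Psi\rangle_{N-2}\lesssim\delta u^\gamma\min\bigl(u^{1/2}w^{\kappa/4},\,uw^{\kappa/2-1/4}\bigr),\qquad|\Psi_w|_{N-3}\lesssim\delta u^{1+\gamma}w^{\kappa/2-1}.
\end{equation}
Near the light cone we cannot afford the loss $u^\gamma$. The next proposition removes it there.

\begin{prop}\label{prop:point}
Let $\sA=|A|_M$, $\sB=\langle B\rangle_M$, $\sC=|C|_M$ and $L=\min(u^\gamma,w^\sigma)$. Then
\begin{equation}\label{eq:point}
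\begin{gathered}
\sA\lesssim\delta Lu^{-1/2}w^{-1/2},\qquad\sB\lesssim\delta Lu^{-1/2}\mu^{1/2}w^{\kappa/2},\\
\sC\lesssim\delta Lu^{-1/2}\min\bigl(w^{(\kappa-1)/2},\mu^{1/2}w^{\sigma/2}\bigr),
\end{gathered}
\end{equation}
and also
\begin{equation}\label{eq:trade}
\sA\lesssim\delta w^{-(1+\kappa)/2},\qquad\sB\lesssim\delta.
\end{equation}
\end{prop}

\begin{proof}
Since $\nu\geq\frac12$, the bounds \eqref{eq:crude} and \eqref{eq:crude2} give \eqref{eq:point} with $u^\gamma$ in place of $L$. They also give $\sA\lesssim\delta u^{1/2+\gamma}w^{\kappa/2-1}$ and $\sB\lesssim\delta u^{1/2+\gamma}w^{\kappa/2-1/4}$. Geometric means with exponents $\frac34$ and $\frac14$ yield
\[ \sA\lesssim\delta u^{\gamma-1/4}w^{(\kappa-5)/8},\qquad\sB\lesssim\delta u^{\gamma-1/4}w^{\kappa/2-1/16},\]
which proves \eqref{eq:trade}. It remains to prove \eqref{eq:point} in the region $w\leq u^c$, where $L=w^\sigma$.

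In this region, write $\Rem_s$ for a function with $|\Rem_s|_{k'}\lesssim\delta u^{-s+K_0c}$. Here $K_0$ is an absolute constant, which increases finitely many times below. We fix $c$ so that its final value satisfies $K_0c\leq\frac14$. The order $k'$ starts at $N-2$ and drops by at most four in total, so it stays above $M$. By Lemma \ref{lem:prod} we have $\Rem_s\Rem_{s'}=\Rem_{s+s'}$. Integration in $w$ from $0$ preserves $\Rem_s$.

\textbf{The asymptotic equation.} By \eqref{eq:crude}, $\Psi=\Rem_0$. Then \eqref{eq:main} gives $\Psi_{uw}=\Rem_{1/2}$, and so $\Psi_u=\Rem_{1/2}$. Therefore
\[ A=\Rem_{1/2},\qquad B=\Rem_1,\qquad C=\Rem_{3/2}.\]
Let $p=\Psi_w$ and $Q=\int_0^w|p|^2\,\D w'$. Inserting these orders and \eqref{eq:h}, \eqref{eq:hprecise} into \eqref{eq:main}, we find
\[ -2p_u-2(a\cdot\psi_u)p_w=u^{-\nu}|p|^2b+u^{-2\nu}|p|^2\bigl((a\cdot p)b-(a\cdot b)p\bigr)+\Rem_{3/2}.\]
In particular,
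\begin{equation}\label{eq:first}
2p_u=-u^{-\nu}|p|^2b+\Rem_1,\qquad 2\Psi_u=-u^{-\nu}Qb+\Rem_1.
\end{equation}
Hence $2\psi_u=-u^{-2\nu}Qb+\Rem_{3/2}$. Substituting this back gives
\begin{equation}\label{eq:asym}
2p_u=-u^{-\nu}|p|^2b+u^{-2\nu}\bigl((a\cdot b)(Qp)_w-|p|^2(a\cdot p)b\bigr)+\Rem_{3/2}.
\end{equation}

\textbf{The cancellation.} By \eqref{eq:first},
\[ \partial_u\bigl(u^{-\nu}|p|^2a\bigr)=u^{-\nu}|p|^2b-u^{-2\nu}|p|^2(b\cdot p)a+\Rem_{3/2}.\]
Adding this to \eqref{eq:asym} removes the quadratic term. The cubic terms that remain are $u^{-2\nu}$ times
\[ (a\cdot b)(Qp)_w-|p|^2\bigl((a\cdot p)b+(b\cdot p)a\bigr).\]
With $p$ frozen, this is exactly the $u$ derivative of $\frac12|a|^2(Qp)_w-|p|^2(a\cdot p)a$. Since $p_u$ and $Q_u$ are $\Rem_{1/2}$, the function
\begin{equation}\label{eq:normalform}
\tilde p\eqdef p+\tfrac12u^{-\nu}|p|^2a+u^{-2\nu}\Bigl(\tfrac12|p|^2(a\cdot p)a-\tfrac14|a|^2(Qp)_w\Bigr)
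\end{equation}
satisfies
\begin{equation}\label{eq:transport}
\partial_u\tilde p=\Rem_{3/2},\qquad\tilde p-p=\Rem_{1/2}.
\end{equation}

\textbf{Integration.} Fix $w$ and integrate \eqref{eq:transport} from $u_1=w^{1/c}$. Using \eqref{eq:crude} at $u_1$,
\[ |p|_M(u,w)\lesssim\delta u_1^\gamma w^{-1/2}+\delta u_1^{-1/4}\lesssim\delta w^{\sigma-1/2}.\]
This is the bound for $\sA$. It implies $|Q|_M\lesssim\delta^2w^{2\sigma}$, so \eqref{eq:first} gives $\sB\lesssim\delta u^{-1}w^{\kappa/2}$. Finally, $\sC\lesssim\delta u^{-5/4}\lesssim\delta u^{-1}w^{-1/2}$. As $u^{-1/2}\lesssim\mu^{1/2}$, these bounds imply \eqref{eq:point}.
\end{proof}

We next compare these bounds with the weights \eqref{eq:weights}.

\begin{lem}\label{lem:weights}
The following estimates hold:
\begin{gather}
\sA+w^{-1/2}\sC+\sC^2\lesssim\delta\min(\omega_w,\omega_u),\quad\sC\lesssim\delta\min(\omega_w,\omega_i),\quad\Lambda\sC\lesssim\delta,\label{eq:W0}\\
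w^{-\kappa}\sA\lesssim\delta\omega_i^2,\qquad w^{-\kappa}\sC\lesssim\delta\omega_w\omega_i,\qquad w^{-\kappa}(\sB+\sC)\lesssim\delta\omega_w^2,\label{eq:W1}\\
\Lambda\bigl(\sA^2+\sA\sB+\sC^2+u^{-1}(\sA+\sC)+w^{-1/2}(\sB+\sC)\bigr)\lesssim\delta\omega_w,\label{eq:WA}\\
\Lambda\bigl(\sA^2+\sA\sC+w^{-1/2}\sA\bigr)\lesssim\delta\omega_u,\label{eq:WB}\\
\Lambda\bigl(u^{-1}(\sA+\sC^2)+w^{-1/2}\sC\bigr)\lesssim\delta\omega_i.\label{eq:WC}
\end{gather}
\end{lem}

\begin{proof}
We use $u^{-1/2}\lesssim\mu^{1/2}\lesssim1$, $L\leq w^\sigma$ and $Lu^{-1/2}\leq1$. From \eqref{eq:point},
\begin{equation}\label{eq:point2}
\begin{gathered}
\sA\lesssim\delta\mu^{1/2}w^{\sigma-1/2},\qquad\sB\lesssim\delta\mu w^{\sigma+\kappa/2},\\
\sC\lesssim\delta\min\bigl(\mu^{1/2}w^{\sigma+(\kappa-1)/2},\ \mu w^{3\sigma/2}\bigr).
\end{gathered}
\end{equation}
Since $\sigma=\kappa/4$ and $\omega_i^2\geq\mu^{1/2}w^{-(1+\kappa+\sigma)/2}$, these bounds and \eqref{eq:trade} give \eqref{eq:W1} and the first two parts of \eqref{eq:W0}. Again from \eqref{eq:point},
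\begin{align*}
\Lambda\sA&\lesssim\delta L\bigl(w^{-1/2}+u^{-1/2}w^{-\kappa/2}\bigr)\lesssim\delta w^{-\kappa/2},\\
\Lambda\sC&\lesssim\delta L\bigl(w^{(\kappa-1)/2}+u^{-1/2}\bigr)\lesssim\delta\min(1,w^{1/2}\omega_i),\\
\Lambda w^{-1/2}(\sB+\sC)&\lesssim\delta Lu^{-1/2}\bigl(w^{(\kappa-1)/2}+\mu^{1/2}\bigr)\lesssim\delta\omega_w.
\end{align*}
Each term of \eqref{eq:WA}--\eqref{eq:WC} is bounded by one of these three lines, together with \eqref{eq:W0}, $\sA\lesssim w^{-1/2}$ and $u^{-1}\lesssim\mu^{1/2}$.
\end{proof}

\subsection{Closing the bootstrap}

\begin{thm}[Improved energy bound]\label{thm:boot}
If $\delta$ is small enough, then \eqref{eq:BA} implies $\mathfrak E(T)\leq C_1\epsilon$, with $C_1\geq1$ independent of $T$, $\epsilon$ and $\delta$.
\end{thm}

\begin{proof}
We apply Proposition \ref{prop:energy} to $\Phi=(\Gamma^I\Psi)_{|I|\leq N}$, with $U=\operatorname{diag}(u^{2j})$. By Lemma \ref{lem:comm}, the components of $E_\alpha$ and the functions $Z^Ie_\alpha\Psi$, $|I|\leq N$, are combinations of one another. Set
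\[ \mathfrak D^2\eqdef\sum_\alpha\omega_\alpha^2|e_\alpha\Psi|_N^2+\mu w^{-2}|\Psi|_N^2.\]
By \eqref{eq:hardy}, the left side of \eqref{eq:energy} controls $\iint\rho\,\mathfrak D^2$. By \eqref{eq:gns},
\[ u^{-2}\langle\Psi\rangle_N^2\lesssim\mu\,|\Psi|_N|e\Psi|_N\lesssim w^{1+\kappa/2}\mathfrak D^2.\]
Therefore
\begin{equation}\label{eq:top}
u^\nu\bigl(\omega_w|A|_N+\omega_u\langle B\rangle_N+\omega_i|C|_N\bigr)\lesssim\mathfrak D.
\end{equation}

\textbf{The estimates for $h$.} By \eqref{eq:h} and Sobolev embedding in $Y$,
\[ \sh^{uu}\lesssim\sA^2,\quad\sh^{ui}\lesssim\sA\sC,\quad\sh^{ij}\lesssim\sA+\sC^2,\quad\sh^{wi}\lesssim\sC,\quad\sh^{ww}\lesssim\sB+\sC.\]
The first part of \eqref{eq:H1} follows from \eqref{eq:WB} when $(\alpha,\beta)$ is $(u,u)$, $(u,i)$ or $(i,u)$. It follows from \eqref{eq:WC} for $(i,j)$ and $(w,i)$, and from \eqref{eq:WA} for $(i,w)$ and $(w,w)$. The second part follows from \eqref{eq:W0} and \eqref{eq:W1}. Condition \eqref{eq:H2} follows from \eqref{eq:trade} and \eqref{eq:W0}.

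\textbf{The oscillating term.} Commute \eqref{eq:main} using Lemma \ref{lem:comm}. Consider the terms produced by $u^\nu b|A|^2$. In each of them, absorb $u^\nu$ into the factor with more derivatives, and express that factor through $E_w$. These terms then take the form $\cM E_w$. The entries of $\cM$ are combinations of products of components of $b^{(l)}$ and $Z^JA$, with $|J|\leq N/2$.

Define $\cN$ by replacing each $b^{(l)}$ with $a^{(l)}$. Then $|\cM|+\sum_{|I|\leq1}|Z^I\cN|\lesssim\sA$. Since $\partial_uA=\partial_w\psi_u$, estimate \eqref{eq:gain} gives
\[ |\partial_u\cN-\cM|\lesssim u^{-1}\sA+w^{-1/2}\sB.\]
So \eqref{eq:H3} follows from \eqref{eq:point2}.

\textbf{The remaining terms.} Let $F$ collect all other terms of the commuted equation. The term $h^{\alpha\beta}Z^ID_{\alpha\beta}\Psi$ has been absorbed into $U^{-1}P\Phi$. To every other second derivative we apply \eqref{eq:second}, with the indices ordered as $(u,u)$, $(u,i)$, $(i,j)$, $(w,i)$, $(w,w)$. By \eqref{eq:h} and \eqref{eq:main}, each term of $F$ other than the source is then bounded pointwise by $u^\nu$ times a differentiated copy of one of the monomials
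\begin{equation}\label{eq:list}
\begin{gathered}
AAA,\qquad AAB,\qquad ACC,\qquad u^{-1}AA,\qquad u^{-1}AC,\qquad u^{-1}CCC,\\
w^{-1/2}AB,\qquad w^{-1/2}AC,\qquad w^{-1/2}CC.
\end{gathered}
\end{equation}
There may be extra factors $Z^JA$, $Z^JB$, $Z^JC$, which come from differentiating the smooth coefficients. Each factor carries at most $N$ derivatives, and the total is at most $N+1$.

Call a factor with the most derivatives the \emph{top} factor. All the others carry at most $M-n$ derivatives. Every monomial contains an $A$ or a $C$, so in Lemma \ref{lem:prod} we may always measure $B$ in the uniformly local norm. We bound the top factor by \eqref{eq:top}, and the others by $\sA,\sB,\sC$, which are all $O(\delta)$. There are four cases.
\begin{itemize}
\item The top factor is an $A$ of the monomial. What remains is one of $\sA^2$, $\sA\sB$, $\sC^2$, $u^{-1}\sA$, $u^{-1}\sC$, $w^{-1/2}\sB$, $w^{-1/2}\sC$. We use \eqref{eq:WA}.
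\item The top factor is a $B$ of the monomial. What remains is $\sA^2$ or $w^{-1/2}\sA$. We use \eqref{eq:WB}.
\item The top factor is a $C$ of the monomial. What remains is one of $\sA\sC$, $w^{-1/2}\sA$, $u^{-1}\sA$, $u^{-1}\sC^2$, $w^{-1/2}\sC$. We use \eqref{eq:WB}, \eqref{eq:WC} and $\omega_u\leq\omega_i$.
\item The top factor comes from a coefficient. We need $\Lambda$ times the whole monomial to be $O(\delta\min(\omega_w,\omega_u))$. If the monomial contains an $A$, this follows from the first case and the bound on $\sA$ in \eqref{eq:W0}. For $u^{-1}CCC$ and $w^{-1/2}CC$ it follows from \eqref{eq:W0} directly.
\end{itemize}
In every case we obtain $\Lambda\|F\|\lesssim\delta\mathfrak D+|\mathfrak f|_N$.

\textbf{Conclusion.} Proposition \ref{prop:energy} now gives
\[ \iint_{\cD_T}\rho\,\mathfrak D^2\lesssim\delta^2\iint_{\cD_T}\rho\,\mathfrak D^2+\epsilon^2.\]
Hence $\iint u^{-2\gamma}\mathfrak D^2\lesssim\epsilon^2$, uniformly in the choice of $\mu_2$. This bounds the second part of $\mathfrak E(T)^2$. Choosing $\mu_2=1$ on $[u_0-1,u_0]$ bounds the first part.
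\end{proof}

Take $\delta=2C_1\epsilon$. The solution vanishes for $T\leq2$, and $\mathfrak E$ is continuous in $T$. The sets $(\cD_T\times\R^n)\cap\cK$ are compact. On them the level sets of $u+w^{1-\kappa}$ remain uniformly spacelike, and \eqref{eq:crude} controls the $C^2$ norm of $\psi$. The usual continuation argument shows that $\psi$ is global, and that \eqref{eq:BA} holds for all $T$.

\subsection{Decay of the perturbation}
Let $F_1=u^\nu|A|^2a$. By \eqref{eq:crude},
\[ |F_1|_M\lesssim\delta u^{2\gamma-1/2}w^{-1}.\]
The difference $\partial_uF_1-u^\nu b|A|^2$ is $u^\nu$ times terms of the types $u^{-1}AA$ and $w^{-1/2}AB$. So $P_0\Psi=\partial_uF_1+F_2$, where $F_2$ consists of the source and of $u^\nu$ times the monomials \eqref{eq:list}, with at most one extra derivative.

In each monomial we bound one factor by $u^\nu(\sA+\sC)\lesssim\delta u^\gamma w^{(\kappa-1)/2}$. The factor can be chosen so that the rest is at most a multiple of
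\[ \sA^2+u^{-1}(\sA+\sC^2)+w^{-1/2}(\sB+\sC)\lesssim\mu u^{2\gamma}w^{(\kappa-1)/2}.\]
Hence $|F_2|_{M-1}\lesssim\delta\mu u^{3\gamma}w^{\kappa-1}$.

Apply Lemma \ref{lem:riemann} to $\partial_Y^J\partial_z^K\Psi$, with $|J|+|K|\leq M-3$ and $u_*=\min(u,w^{1/2})$. Since $\int_1^u\mu\lesssim u^\gamma$, we obtain
\[ \|\partial_Y^J\partial_z^K\Psi\|\lesssim\delta u^{4\gamma}w^{\kappa+1/4}.\]
By \eqref{eq:agmon} and \eqref{eq:crude}, we then also have
\[ \|\partial_Y^J\partial_z^K\Psi\|_{\mathrm{ul}}^2\lesssim\delta^2u^{1+5\gamma}w^{3\kappa/2-1/4}.\]
For $|K|\leq k$, Sobolev embedding in $Y$ gives
\[ |\partial_z^K\psi|\lesssim\delta(uw)^\kappa\min\bigl(u^{-1/2}w^{1/4},\,w^{-1/8}\bigr)\leq\delta(uw)^{\kappa-1/14}.\]
The last step is a geometric mean with exponents $\frac17$ and $\frac67$.

On $\cK$ we have $1+|t|\lesssim u+v\lesssim uw$. The change of variables from $(t,x)$ to $(u,v,y)$ has bounded derivatives of every positive order. Since $\frac1{14}-\kappa>\frac1{20}$, this proves \eqref{eq:maindecay}, and with it Theorem \ref{thm:stab}. \qed

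\begin{rmk}[Radiation field]\label{rmk:radiation}
By \eqref{eq:transport}, $u^\nu\psi$ converges as $u\to\infty$ to a function $\Psi_\infty(w,Y)$. For bounded $w$ the error is $O(u^{-1/4})$, also after one $w$ derivative. Since $t\approx u$ along each ray with $(w,Y)$ fixed, this is the free decay rate.

When $d=2$ a train nevertheless behaves differently from a pulse. Let $f'$ be periodic and non-constant, let $\beta>0$ be the mean of $|b|^2$, and let $Q_\infty=\int_0^w|\partial_w\Psi_\infty|^2$. Then \eqref{eq:first} gives, for fixed $w$,
\[ \int_1^{u_0}\!\!\int|\psi_u|^2\,u\,\D Y\,\D u=\tfrac14\beta\,\|Q_\infty(w,\cdot)\|^2\ln u_0+O(1).\]
So whenever $\Psi_\infty\not\equiv0$, the perturbation has infinite energy flux through all sufficiently late light cones $\{w=\text{const}\}$.
\end{rmk}

\section{Instability of non-simple waves}

We now prove Theorem \ref{thm:class}. The notation of Sections \ref{sec:sob}--\ref{sec:stab} is no longer in force.

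\subsection{The geometry of the background}
Let $\Sigma\subset\R^{1,1+m}$ be the graph of $\mr\phi$, with position vector $X$, and let $\langle\cdot,\cdot\rangle$ be the Minkowski product. The function $t$ solves the wave equation on $\Sigma$ and has timelike gradient. Let $\theta$ be a conjugate function, so that $\D\theta$ is the Hodge dual of $\D t$. Then $\theta$ is strictly monotone on each time slice, and changes by a constant over one spatial period. After scaling and a choice of sign, this constant is $2\pi$.

Thus $(t,\theta)\in\R^2$ are global coordinates, and the induced metric is $\Omega(-\D t^2+\D\theta^2)$ with $\Omega>0$. Since $X$ solves the wave equation, we have the classical representation
\begin{equation}
X=X_+(t+\theta)+X_-(t-\theta).
\end{equation}
The vectors $X_\pm'$ are null, linearly independent and $2\pi$-periodic, with time component $\frac12$. In particular $X(t+2\pi,\theta)-X(t,\theta)$ is constant. So $\partial\mr\phi$ is periodic in $x^1$, and is also invariant under a shift $(t,x^1)\mapsto(t+2\pi,x^1+x_0)$.

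\begin{lem}\label{lem:simple}
If $\mr\phi$ is simple, it is stable. If it is not simple, then no non-zero causal vector is everywhere tangent to $\Sigma$.
\end{lem}

\begin{proof}
A constant null tangent vector is parallel, at each point, to $X_+'$ or to $X_-'$. The arguments of these two vectors are independent, so one of them is constant, say $X_+'$. Rotate the spatial variables so that $X_+'=\frac12(1,1,0)$. Then $t-x^1$ is a function of $t-\theta$ with positive periodic derivative, and the last $m$ coordinates depend only on $t-\theta$. So $\Sigma$ is the graph of some $f(t-x^1)$ with $f'$ periodic, and Theorem \ref{thm:stab} applies.

The rotation preserves $t$, and $\Sigma$ is a graph with bounded derivatives in both positions. By the inverse function theorem, small compactly supported perturbations of the two graphs correspond, with comparable $C^k$ norms. Hence $\mr\phi$ is stable.

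Now suppose that a timelike vector $V$ is everywhere tangent. Then $X_-'(t-\theta)$ gives the second null direction in the span of $V$ and $X_+'(t+\theta)$. Fixing $t+\theta$ shows that $X_-'$ is constant, so $\mr\phi$ is simple.
\end{proof}

For the rest of the paper $\mr\phi$ is not simple. Let $V^\perp$ be the component of $V\in\R^{1,1+m}$ normal to $\Sigma$. Define a matrix function on the torus $\mathbb T^2=(\R/2\pi\mathbb Z)^2$ by
\[ \mathcal P(t,\theta)V\eqdef\Omega\,V^\perp.\]
A bar will denote the average over $\mathbb T^2$.

\begin{lem}\label{lem:negative}
The matrix $\overline{\mathcal P}$ has an algebraically simple negative eigenvalue $-s_0^2$, with $s_0>0$.
\end{lem}

\begin{proof}
Let $E=\operatorname{diag}(-1,1,\dots,1)$ and $\Pi=E\overline{\mathcal P}$. Then $\Pi$ is the symmetric matrix of the quadratic form $\overline{\Omega\langle V^\perp,V^\perp\rangle}$. The normal spaces are spacelike, so $\Pi\geq0$, and $\ker\Pi$ consists of the vectors that are everywhere tangent.

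By Lemma \ref{lem:simple}, $\ker\Pi$ is spacelike or trivial. Its Minkowski orthogonal complement is $E(\operatorname{ran}\Pi)$, and it contains a timelike vector. Hence so does $\operatorname{ran}\Pi=\operatorname{ran}\Pi^{1/2}$. The symmetric matrix $\Pi^{1/2}E\,\Pi^{1/2}$ therefore has a negative eigenvalue. It has only one, counted with multiplicity, because $E$ does. Finally, this matrix has the same characteristic polynomial as $E\Pi=\overline{\mathcal P}$.
\end{proof}

\subsection{The growing modes}

\begin{proof}[Proof of Theorem \ref{thm:class}(1)]
We first solve
\begin{equation}\label{eq:W}
(\partial_t^2-\partial_\theta^2)W+\zeta^2\mathcal PW=0,\qquad W=e^{\lambda t}(V+W_1),\qquad\lambda=s\zeta.
\end{equation}
Here $V$ is a constant vector, $W_1$ has mean zero on $\mathbb T^2$, and $s$ is real and near $s_0$.

On the Fourier mode $(j,l)\neq(0,0)$, the operator $(\partial_t+\lambda)^2-\partial_\theta^2$ has symbol
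\[ (\lambda+i(j+l))(\lambda+i(j-l)).\]
This has modulus at least $\lambda$. So on mean zero functions the operator has an inverse $R_\lambda$, of $L^2$ norm at most $1/\lambda$. Equation \eqref{eq:W} is equivalent to
\begin{gather*}
W_1=-\zeta^2R_\lambda\bigl(\mathcal P(V+W_1)-\overline{\mathcal P(V+W_1)}\bigr),\\
s^2V+\overline{\mathcal P}V+\overline{\mathcal PW_1}=0.
\end{gather*}
Since $\zeta^2\|R_\lambda\|=O(\zeta)$, a Neumann series solves the first equation. The solution is real, linear in $V$ and continuous in $s$, with $\|W_1\|_{L^2}\lesssim\zeta|V|$. Taking difference quotients shows that it is smooth.

The second equation now reads $(s^2+\overline{\mathcal P}+O(\zeta))V=0$. By Lemma \ref{lem:negative}, $\det(s^2+\overline{\mathcal P})$ changes sign at $s_0$. So for small $\zeta$ there is a solution $V\neq0$, with $s\to s_0$ as $\zeta\to0$.

We claim that $\dot X=W\cos(\zeta x^2)$ preserves the minimality of $\Sigma\times\R^{d-1}$ to first order. Let $\partial_\pm$ be the derivatives in the null coordinates $t\pm\theta$. By \eqref{eq:W}, $\partial_+\partial_-W$ is normal. Hence $\langle X_\pm',\partial_\pm W\rangle$ depends only on $t\pm\theta$. It also tends to zero uniformly as $t\to-\infty$, so it vanishes. This says that the variations $\dot g_{\pm\pm}$ of the induced metric vanish, and therefore so do $\dot g^{\mp\mp}$.

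The mean curvature vector is $(g^{ab}\partial_a\partial_bX)^\perp$. In our coordinates $g^{ab}\partial_a\partial_bX=0$ on the background, and the only non-zero second derivatives of $X$ are $X_\pm''$. So the variation of the mean curvature is
\[ (g^{ab}\partial_a\partial_b\dot X)^\perp=\bigl(\Omega^{-1}(\partial_\theta^2-\partial_t^2)W-\zeta^2W\bigr)^\perp\cos(\zeta x^2)=0,\]
as claimed.

The corresponding variation of the graph function is $\dot X^{\mathrm{vert}}-\dot X^\alpha\partial_\alpha\mr\phi$, where $\dot X^{\mathrm{vert}}$ denotes the last $m$ components. It solves the linearized equation and has the form stated in the theorem. It vanishes identically only if $W^\perp\equiv0$. In that case \eqref{eq:W} would give $\lambda^2V=0$, which is false.
\end{proof}

\subsection{The nonlinear instability}

\begin{proof}[Proof of Theorem \ref{thm:class}(2)]
Let $\vec\psi=(\psi,\partial_t\psi)$, and write $\|\cdot\|_k$ for the norm of $C^k(\R^d)$. Solving \eqref{eq:membrane} for $\partial_t^2\phi$ gives
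\[ \partial_t\vec\psi=\mathcal L(t)\vec\psi+\mathcal Q(\vec\psi).\]
Here $\mathcal L$ is the linearized operator. The term $\mathcal Q$ is a smooth function of $\vec\psi$ and of at most two of its spatial derivatives. It is periodic in $(t,x)$ and vanishes to second order at zero. Let $\mathcal S(t,s)$ be the linear propagator. Energy estimates and finite speed of propagation bound it from $C^{k+d+1}$ to $C^k$, with at most exponential growth in $t-s$.

\textbf{The growth rate.} For $N\geq d+1$, let $\lambda_N$ be the infimum of all $\lambda$ such that
\[ \|\mathcal S(t,s)\|_{C^N\to C^0}\lesssim e^{\lambda(t-s)}\qquad\text{for }t\geq s\geq0.\]
These numbers are finite and non-increasing in $N$. By part (1), their limit $\lambda_*$ is positive. Fix $j$ with $\lambda_j<1.2\lambda_*$, and put $\lambda'=0.9\lambda_*$ and $k=4(j+2)$. By interpolation there is $\delta_1>0$ such that
\begin{equation}\label{eq:superlinear}
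\|\vec\psi\|_k\leq\delta_1\quad\Longrightarrow\quad\|\mathcal Q(\vec\psi)\|_j\lesssim\|\vec\psi\|_{j+2}^2\lesssim\|\vec\psi\|_0^{3/2}.
\end{equation}
For small $\delta_1$, a solution can be continued as long as $\|\vec\psi\|_k\leq\delta_1$.

\textbf{Localized growing data.} Choose $R$ so that the translates of $B(0,R)$ by a lattice of spatial periods cover $\R^d$. We claim that for every $N\geq k$,
\begin{equation}\label{eq:unbounded}
\sup\bigl\{e^{-\lambda't}\|\mathcal S(t,0)\vec\varphi\|_0:\ t\geq0,\ \vec\varphi\in C_0^\infty(B(0,R)),\ \|\vec\varphi\|_N=1\bigr\}=\infty.
\end{equation}
Suppose not. A periodic partition of unity and finite speed of propagation then give
\[ \|\mathcal S(t,0)\|_{C^N\to C^0}\lesssim(1+t)^de^{\lambda't}.\]
For a general initial time, evolve to the next multiple of $2\pi$ and use the periodicity of the background. This gives $\lambda_{N+d+1}\leq\lambda'<\lambda_*$, a contradiction.

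\textbf{The nonlinear solution.} Let $K>1$ be large. By \eqref{eq:unbounded} there are $\vec\varphi$ as above and a first time $t_*$ at which $e^{-\lambda't}\|\mathcal S(t,0)\vec\varphi\|_0=K$. For a small $\delta_2>0$, set
\[ \epsilon=\delta_2K^{-1}e^{-\lambda't_*},\qquad q(t)=\delta_2e^{-\lambda'(t_*-t)}.\]
Then $\|\epsilon\,\mathcal S(t,0)\vec\varphi\|_0\leq q(t)$ on $[0,t_*]$, with equality at $t_*$.

Let $\vec\psi$ be the solution with data $\epsilon\vec\varphi$. Suppose that $\|\vec\psi\|_k$ does not reach $\delta_1$ by time $t_*$. As long as $\|\vec\psi\|_0\leq2q$, Duhamel's formula and \eqref{eq:superlinear} give
\[ \|\vec\psi(t)-\epsilon\,\mathcal S(t,0)\vec\varphi\|_0\lesssim\int_0^te^{1.2\lambda_*(t-s)}q(s)^{3/2}\,\D s\lesssim q(t)^{3/2},\]
because $\frac32\lambda'>1.2\lambda_*$. The constants do not depend on $N$ or $K$. Fix $\delta_2$ so small that this difference is at most $q(t)/2$. By continuity the bound holds up to $t_*$, and so $\|\vec\psi(t_*)\|_0\geq\delta_2/2$.

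In either case $\|\vec\psi\|_k$ reaches $\delta_*=\min(\delta_1,\delta_2/2)$ by time $t_*\leq\ln(1/\epsilon)/\lambda'$. Since $\epsilon\leq\delta_2/K$ is arbitrarily small, this proves part (2). Together with Lemma \ref{lem:simple}, it completes the proof of Theorem \ref{thm:class}.
\end{proof}

\end{document}
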